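\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{\bf Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Sp}{\mathbb S}
\newcommand{\E}{\mathcal E}
\newcommand{\J}{\mathcal J}
\newcommand{\Ent}{\operatorname{Ent}}

\begin{document}

\title[Sharp inequalities for noncompact symmetric spaces]{Sharp Hardy-Littlewood-Sobolev and Onofri type inequalities for noncompact symmetric spaces of higher rank}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ be a Riemannian symmetric space of noncompact type, of arbitrary rank, with reduced root system. We prove the sharp Hardy-Littlewood-Sobolev inequality and its reverse on the Furstenberg boundary of $X$. The best constant is a value of Harish-Chandra's $c$-function, and the extremals are exactly the powers of the Poisson kernel. The borderline case gives an exponential inequality of Onofri-Beckner type with optimal exponent and optimal constant. We also obtain sharp Sobolev inequalities for complementary series and sharp estimates for eigenfunctions of the Laplace-Beltrami operator on $X$. The proofs rest on a monotonicity formula for a kinetic equation on the sphere.
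\end{abstract}

\maketitle

\section{Introduction}

Sobolev inequalities with optimal constants, together with their borderline forms of exponential type, are basic tools of geometric analysis. On Euclidean domains of finite measure, the optimal exponent in the borderline case was found by Moser \cite{Mo} for one derivative and by Adams \cite{Ad} for higher derivatives. Li, Lu and Yang \cite{LLY} treated all fractional orders on real hyperbolic spaces. Bhowmik then passed to a symmetric space $X=G/K$ of noncompact type and arbitrary rank. Write $\Delta$ for its Laplace-Beltrami operator, $\rho$ for the half-sum of the positive roots, and $p'=p/(p-1)$.

\begin{thm}\cite{Bh}\label{thm-Bh}
Let $n=\dim X\geq3$, $1<p<\infty$ and $\zeta>2|\rho||1/2-1/p|$. There is a constant $C$ such that
\[
\int_X\Phi_p\big(\beta_0|u|^{p'}\big)\,dx\leq C\qquad\text{whenever}\qquad\big\|(-\Delta-|\rho|^2+\zeta^2)^{n/2p}u\big\|_p\leq1 .
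\]
Here $\Phi_p$ is the exponential function without its Taylor terms of degree less than $p-1$, and $\beta_0$ is the Euclidean Adams exponent. It cannot be increased.
\end{thm}

The exponent $\beta_0$ is a local quantity. It does not see the root system, and the theorem identifies neither the best $C$ nor an extremal. The classical inequalities for which everything is known are invariant under a noncompact group. Their model is the following theorem of Lieb \cite{Li} ($t<1$) and of Dou and Zhu \cite{DZ} ($t>1$, see also \cite{NN}).

\begin{thm}\label{thm-Li}
Let $d\geq1$, $0<t<1$ and $p=2/(1+t)$. For nonzero $f,h\geq0$ in $L^p(\Sp^d)$, with normalized measure,
\[
\iint f(\xi)\,|\xi-\eta|^{d(t-1)}\,h(\eta)\,d\xi\,d\eta\leq\Big(\int|\xi-\eta|^{d(t-1)}d\eta\Big)\|f\|_p\|h\|_p .
\]
For $t>1$ the inequality is reversed. Equality holds exactly when $f^p$ and $h^p$ are multiples of $\big((1-|y|^2)/|\xi-y|^2\big)^d$ for the same $y\in\R^{d+1}$, $|y|<1$.
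\end{thm}

At $t=1$ one obtains the logarithmic inequality of Carlen and Loss \cite{CL} and Beckner \cite{Be}. Its dual is the Moser-Trudinger inequality of Onofri \cite{On} and Beckner, with best constant and extremals. Theorem \ref{thm-Li} is also the source of sharp Poincar\'e-Sobolev constants on hyperbolic spaces, see \cite{LY}.

The sphere is the boundary of the real hyperbolic space. For the boundary of the complex hyperbolic space, the sharp inequality with $t<1$ is due to Frank and Lieb \cite{FL} and the borderline case to Branson, Fontana and Morpurgo \cite{BFM}. Christ, Liu and Zhang \cite{CLZ} treated the other rank one spaces for part of the range of $t$. For groups of higher rank, sharp invariant inequalities are known on some special homogeneous spaces. Examples are the Lutwak-Zhang inequalities \cite{LZ} on projective space and the inequalities of Christ \cite{Ch} and Drouot \cite{Dr} for the $k$-plane transform. We know of no analogue of Theorem \ref{thm-Li} on the Furstenberg boundary of an irreducible space of rank at least two.

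In this article we prove such an analogue in every rank. \emph{We assume throughout that the restricted root system of $X$ is reduced.} This covers all split groups and all complex groups. The simple groups that are left out are, up to covering, $SU(k,l)$ and $Sp(k,l)$ with $k\neq l$, $SO^*(4l+2)$, $E_{6(-14)}$ and $F_{4(-20)}$.

Let $B=K/M$ be the Furstenberg boundary, $db$ its $K$-invariant probability measure and $P(x,b)$ the Poisson kernel. The role of $(|\xi-\eta|/2)^d$ is played by the Knapp-Stein kernel $\delta:B\times B\to[0,1]$, defined in (\ref{defn-delta}). For a root $\alpha$ of multiplicity $m_\alpha$ put $\rho_\alpha=\langle\rho,\alpha\rangle/\langle\alpha,\alpha\rangle$. By the Gindikin-Karpelevich formula, for $t>0$,
\begin{equation}\label{GK}
C(t):=\int_B\delta(b,b')^{t-1}db'=\prod_{\alpha\in\Sigma_+}\frac{\Gamma(t\rho_\alpha)\,\Gamma(\rho_\alpha+m_\alpha/2)}{\Gamma(\rho_\alpha)\,\Gamma(t\rho_\alpha+m_\alpha/2)} .
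\end{equation}
This is Harish-Chandra's function $\mathbf c(-it\rho)$. Our main result is the following.

\begin{thm}\label{thm-HLS}
Let $0<t<1$ and $p=2/(1+t)$. For all nonzero $f,h\geq0$ in $L^p(B)$,
\begin{equation}\label{HLS}
\iint_{B\times B}f(b)\,\delta(b,b')^{t-1}\,h(b')\,db\,db'\leq C(t)\,\|f\|_p\|h\|_p .
\end{equation}
For $t>1$ the inequality is reversed. In both cases, equality holds if and only if $f$ and $h$ are multiples of $P(x,\cdot)^{1/p}$ for the same $x\in X$.
\end{thm}

\begin{rem}
For $G=SL(n,\mathbb C)$, $B$ is the manifold of complete flags in $\mathbb C^n$, and
\[
\delta(V,V')=\prod_{k=1}^{n-1}|\det(V_k,V'_{n-k})|^2,\qquad C(t)=t^{-n(n-1)/2},
\]
the determinants being computed from orthonormal bases. In general $C(t)$ has a pole of order $|\Sigma_+|$ at $t=0$. Hence, in rank at least two, $\delta^{t-1}$ is not in weak $L^{1/(1-t)}$. So O'Neil's convolution lemma, on which \cite{Ad} and \cite{Bh} rely, does not give (\ref{HLS}) with any constant. Complex interpolation gives a finite constant, but not the best one.
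\end{rem}

We turn to the borderline case. A \emph{density} is a function $f\geq0$ with $\int_Bf=1$. Its entropy and its logarithmic potential are
\[
\Ent f=\int_Bf\log f,\qquad Tf(b)=-2\int_B(f(b')-1)\log\delta(b,b')\,db' .
\]

\begin{thm}\label{thm-exp}
For densities $f,h$ of finite entropy, $\int_Bh\,Tf\leq\Ent f+\Ent h$. Consequently
\begin{equation}\label{exp}
\int_B\exp\big(Tf-\Ent f\big)\,db\leq1 .
\end{equation}
Equality holds for $f=h=P(x,\cdot)$, $x\in X$. If the expression in the exponential is multiplied by any $\beta>1$, the integral is no longer bounded independently of $f$.
\end{thm}

On the sphere this is equivalent to the Onofri-Beckner inequality. Next, let
\[
I_tf(b)=\frac1{C(t)}\int_B\delta(b,b')^{t-1}f(b')\,db' ,\qquad t>0 .
\]
For small $t$, the operator $I_t^{-1}$ is the higher rank counterpart of the conformal fractional Laplacian. It defines the invariant norm of a complementary series representation.

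\begin{thm}\label{thm-Sob}
Let $0<t<\min_{\alpha\in\Sigma_+}m_\alpha/(2\rho_\alpha)$. Then $I_t$ is positive definite and, for every $K$-finite function $u$ on $B$,
\[
\|u\|_{2/(1-t)}^2\leq\langle I_t^{-1}u,u\rangle .
\]
Equality holds for constants.
\end{thm}

On $X$ itself we obtain the following estimates. The first concerns the operator of Theorem \ref{thm-Bh} at the critical value of $\zeta$. The second is an inequality of Lebedev-Milin type.

\begin{thm}\label{thm-X}
\begin{enumerate}
\item[(i)] Let $1<p<2$ and $\zeta=2|\rho|(1/p-1/2)$. For $f\in L^p(B)$, the solution $U_f(x)=\int_BP(x,b)^{1/p'}f(b)\,db$ of $(-\Delta-|\rho|^2+\zeta^2)U=0$ satisfies
\[
\Big(\int_K|U_f(kx)|^{p'}dk\Big)^{1/p'}\leq U_1(x)\,\|f\|_p,\qquad x\in X .
\]
\item[(ii)] For a density $f$ of finite entropy, the harmonic function $V_f(x)=\int_B(f(b)-1)\log P(x,b)\,db$ satisfies
\[
\int_K\exp V_f(kx)\,dk\leq\exp\Ent f,\qquad x\in X .
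\]
\end{enumerate}
Both inequalities are equalities for $f=1$.
\end{thm}

Every simple root $\alpha\in\Pi$ defines a fibration of $B$ by spheres, which we call the $\alpha$-fibers. Define $c_\alpha$ by $2\rho=\sum_{\alpha\in\Pi}c_\alpha m_\alpha\alpha$, and put $Q=\sum_\alpha c_\alpha$. We also prove a sharp Loomis-Whitney inequality for these fibrations.

\begin{thm}\label{thm-LW}
Let $X$ have rank at least two and let $p_\alpha=(Q-1)/c_\alpha$. If each $f_\alpha\geq0$ is constant on the $\alpha$-fibers, then
\[
\int_B\prod_{\alpha\in\Pi}f_\alpha\,db\leq\prod_{\alpha\in\Pi}\|f_\alpha\|_{p_\alpha}.
\]
\end{thm}

For $SL(3,\R)$ this is the projective form of Christ's sharp $L^{3/2}\to L^3$ bound for the planar Radon transform \cite{Ch}.

The inequalities of Theorems \ref{thm-HLS} and \ref{thm-exp} come from one monotonicity statement, which appears to be new even on the sphere.

\begin{thm}\label{thm-mono}
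For densities $\mu,\nu$ on $B$ let
\[
\E(t)=\int_B\nu^{(1+t)/2}\,I_t\big(\mu^{(1+t)/2}\big)\,db\in(0,\infty].
\]
Then $\E(t)^{1/t}$ is nondecreasing on $(0,\infty)$, and $\E(1)=1$.
\end{thm}

The operator $I_t$ is a product of Riesz potentials along the fibers. Applying Theorem \ref{thm-Li} to each factor does not prove (\ref{HLS}), because the factors have different orders and some of them may lie in the reverse range. Instead we realize each factor through a kinetic equation whose collision rate is proportional to the order. This yields an entropy inequality that compares any two orders and adds up along the product. The idea of comparing in this way comes from the Schr\"odinger problem for the heat kernel, whose dynamic formulation \cite{CGP,GLR} controls the dependence of the entropic cost on the noise \cite{CT}. The passage between norms and entropies is the usual duality, as in \cite{CC}. We use Theorem \ref{thm-Li} only to determine the cases of equality.

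Section 2 collects the facts we need about $B$ and the factorization of $I_t$. Section 3 contains the kinetic equation, and Section 4 the entropy estimates. The theorems are proved in Section 5.

\section{Symmetric spaces of noncompact type and their boundaries}

The material of this section is standard. We refer to \cite{H,Kn}.

\subsection{Notations}
Let $G$ be a connected noncompact semisimple Lie group with finite center, and write its Iwasawa decomposition $G=KAN$ as $g=\kappa(g)\exp H(g)\,\eta(g)$. Let $\Sigma_+$ be the set of positive restricted roots, $\Pi$ the set of simple ones, and $\rho=\frac12\sum_{\alpha\in\Sigma_+}m_\alpha\alpha$. Let $M$ be the centralizer of $A$ in $K$, $\bar N$ the group opposite to $N$, and $w_0\in K$ a representative of the longest element of the Weyl group. Thus $w_0\rho=-\rho$.

The group $G$ acts on $B=K/M=G/MAN$ with Jacobian $J_g(kM)=e^{-2\rho(H(gk))}$, and $P(gK,b)=J_{g^{-1}}(b)$. With a suitable Haar measure on $\bar N$,
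\begin{equation}\label{int-formula}
\int_Bf\,db=\int_{\bar N}f(\kappa(\bar n)M)\,e^{-2\rho(H(\bar n))}\,d\bar n .
\end{equation}
Put $b_0=eM$ and $\iota(kM)=kw_0M$. Then $\iota$ is an involution of $B$. The $G$-orbit of $(b_0,\iota b_0)$ is open and of full measure in $B\times B$. On this orbit we define
\begin{equation}\label{defn-delta}
\delta\big(kM,\,kw_0\kappa(\bar n)M\big)=e^{-\rho(H(\bar n))},\qquad k\in K,\ \bar n\in\bar N,
\end{equation}
and we set $\delta=0$ elsewhere. Since $\rho(H(\bar n))\geq0$, we have $0\leq\delta\leq1$. Also $\delta(b,\iota b)=1$.

Choose $j>0$ such that $j\rho$ is the highest weight of a finite-dimensional spherical representation, and let $v_0$ be a highest weight vector. This representation is self-dual, and $\delta(kM,k'M)^j=|(kv_0,k'v_0)|$ for a suitably normalized invariant bilinear form. Hence $\delta$ is continuous, symmetric, smooth where it is positive, and
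\begin{equation}\label{cov}
\delta(gb,gb')=J_g(b)^{1/2}\,\delta(b,b')\,J_g(b')^{1/2}.
\end{equation}
In particular $I_t$ is a symmetric Markov operator commuting with $K$, and $I_1f=\int_Bf$. A change of variables in (\ref{cov}) gives
\begin{equation}\label{intertw}
I_t\big(P(x,\cdot)^{(1+t)/2}\big)=P(x,\cdot)^{(1-t)/2},\qquad x\in X,\ t>0 .
\end{equation}

\subsection{Factorization of $I_t$}
For $s>0$ let $R_s$ be the operator on $\Sp^d$ whose kernel is a constant multiple of $|\xi-\eta|^{d(s-1)}$, normalized by $R_s1=1$. On spherical harmonics of degree $k$ it acts by
\begin{equation}\label{eigen}
\prod_{i=0}^{k-1}\frac{2i+d(1-s)}{2i+d(1+s)} .
\end{equation}
As $s\to0$, $R_sf\to f$ uniformly for continuous $f$.

For $\alpha\in\Pi$ let $K_\alpha$ be the centralizer of $\ker\alpha$ in $K$. The $\alpha$-fibers are the sets $kK_\alpha/M$. They are permuted by $G$, and $\iota$ maps them to the $(-w_0\alpha)$-fibers. By the Bruhat decomposition, any two points of $B$ are joined by a finite chain of fibers.

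Since $2\alpha$ is not a root, an $\alpha$-fiber is the boundary of a real hyperbolic space. It is therefore a round sphere $\Sp^{m_\alpha}$, and $db$ induces on it the normalized surface measure. We write $R_{\alpha,s}$ for the operator on $B$ that acts as $R_s$ on each $\alpha$-fiber. Thus $R_{\alpha,1}$ is the mean over the $\alpha$-fibers.

Fix a reduced expression $w_0=r_L\cdots r_1$, where $r_j$ is the reflection in $\alpha_j\in\Pi$. The roots $\beta_j=r_1\cdots r_{j-1}\alpha_j$ enumerate $\Sigma_+$. Put
\[
\sigma_j=2\rho_{\beta_j}/m_{\beta_j},\qquad 1\leq j\leq L .
\]
Any simple root can serve as $\alpha_1$, and any other one as $\alpha_2$.

\begin{lem}\label{lem-fact}
We have $\sigma_1=1$, $\sigma_j\geq1$ and $\sum_{j:\,\alpha_j=\alpha}\sigma_j=c_\alpha$. For every $t>0$,
\[
I_t=R_{\alpha_L,t\sigma_L}\cdots R_{\alpha_1,t\sigma_1}.
\]
\end{lem}

\begin{proof}
Let $\beta\in\Sigma_+$, with reflection $r_\beta$. In the sum $2\langle\rho,\beta\rangle=\sum_{\gamma\in\Sigma_+}m_\gamma\langle\gamma,\beta\rangle$, the terms with $r_\beta\gamma>0$ add up to zero. The others are positive. They include $\gamma=\beta$, which is the only one if $\beta$ is simple. So $\sigma_j\geq1$ and $\sigma_1=1$.

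Let $\lambda_j=r_j\cdots r_1\rho$. Then $\lambda_{j-1}-\lambda_j=\sigma_jm_{\alpha_j}\alpha_j$. The sum over $j$ is $2\rho$, which gives the formula for $c_\alpha$.

Consider functions on $G$ with $\phi(gman)=e^{-(\lambda+\rho)(\log a)}\phi(g)$, and the intertwining operators
\[
A(w,\lambda)\phi(g)=\int_{\bar N\cap w^{-1}Nw}\phi(gw\bar n)\,d\bar n .
\]
They converge absolutely if $\langle\lambda,\alpha\rangle>0$ for all $\alpha\in\Sigma_+$ with $w\alpha<0$. They satisfy $A(w'w,\lambda)=A(w',w\lambda)A(w,\lambda)$ when the lengths of $w'$ and $w$ add (\cite{Sc}, \cite[Chapter VII]{Kn}). We identify $\phi$ with its restriction to $K$. By (\ref{int-formula}) and (\ref{defn-delta}), $A(w_0,t\rho)$ is a multiple of $I_t$.

For a simple reflection $r_\alpha$ the integral runs over a group isomorphic to $\R^{m_\alpha}$. On it, $\bar n\mapsto\kappa(\bar n)M$ is the inverse stereographic projection, $H(\bar n)$ is proportional to the coroot of $\alpha$, and $e^{\alpha(H(\bar n))}=1+|\bar n|^2$ for a suitable Euclidean norm. The chordal distance from $kM$ to $kr_\alpha\kappa(\bar n)M$ is $2(1+|\bar n|^2)^{-1/2}$. Hence $A(r_\alpha,\lambda)$ is a multiple of $R_{\alpha,s}$ with $s=2\langle\lambda,\alpha\rangle/(m_\alpha|\alpha|^2)$. For $\alpha=\alpha_j$ and $\lambda=t\lambda_{j-1}$ this gives $s=t\sigma_j$. So the factorization holds up to a constant. The constant is $1$, since both sides fix the function $1$.
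\end{proof}

\section{A kinetic equation for the Riesz potentials on the sphere}

Let $\mathcal T$ be the set of orthonormal pairs $(\xi,v)$ in $\R^{d+1}$, with its $O(d+1)$-invariant probability measure. For $0<\tau<\pi$ put
\[
z=\cos\tau\,\xi+\sin\tau\,v,\qquad\omega=\sin\tau\,\xi-\cos\tau\,v .
\]
The map $(\xi,v)\mapsto(z,\omega)$ is a measure preserving bijection of $\mathcal T$, and $\xi=\cos\tau\,z+\sin\tau\,\omega$. Thus $\xi$ lies on the boundary of the spherical cap with center $z$ and radius $\tau$. In the coordinates $(z,\omega)$ we define
\[
\J_\tau u(z,\omega)=\int_{\Sp^{d}\cap z^\perp}|\omega-\omega'|^{2-d}\,u(z,\omega')\,d\omega',
\]
where $d\omega'$ is the normalized measure. This operator moves $\xi$ along the boundary of the cap and leaves the cap fixed. For $d=1$ it exchanges the two endpoints of an arc.

\begin{lem}\label{lem-J}
$\J_\tau$ is a symmetric Markov operator. If $\eta\in\Sp^d$ and $z\cdot\eta>\cos\tau$, then
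\[
\J_\tau\big[(1-\xi\cdot\eta)^{-d/2}\big]=\frac{(1-\xi\cdot\eta)^{1-d/2}}{z\cdot\eta-\cos\tau}.
\]
\end{lem}

\begin{proof}
For $r>1$ the function $y\mapsto|r\omega-y|^{2-d}$ is harmonic near the closed unit ball of $z^\perp\cong\R^d$. This is also true for $d=1$ and $d=2$. Apply the Poisson formula and let $r\downarrow1$. We get
\begin{equation}\label{poisson}
\int|\omega-\omega'|^{2-d}\,\frac{1-|y|^2}{|\omega'-y|^d}\,d\omega'=|\omega-y|^{2-d},\qquad|y|<1 .
\end{equation}
The case $y=0$ shows that $\J_\tau1=1$. Symmetry is clear.

Now let $c=z\cdot\eta$, $\Lambda=\frac12(1+c)(1-\cos\tau)$ and $y=\frac{\sin\tau}{2\Lambda}(\eta-cz)$. Then
\[
\Lambda(1+|y|^2)=1-c\cos\tau,\qquad\Lambda(1-|y|^2)=c-\cos\tau>0 .
\]
For $\xi'=\cos\tau\,z+\sin\tau\,\omega'$ it follows that $1-\xi'\cdot\eta=\Lambda|\omega'-y|^2$. Substituting this into (\ref{poisson}) proves the formula.
\end{proof}

Put
\[
\theta(\tau)=\frac d{2\sin\tau},\qquad\mathcal S_\tau=\theta(\tau)(\J_\tau-1).
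\]
The point of the next result is that the order $s$ enters only as a factor in front of $\mathcal S_\tau$. For $d=1$ the equation is a telegraph equation of Goldstein-Kac type.

\begin{prop}\label{prop-kin}
Let $s>0$, and let $f,h$ be positive continuous functions on $\Sp^d$. There are continuous functions $u,w$ on $(0,\pi)\times\mathcal T$, continuously differentiable in $\tau$ and bounded above and below by positive constants, such that
\[
\partial_\tau u=s\,\mathcal S_\tau u,\qquad\partial_\tau w=-s\,\mathcal S_\tau w .
\]
Moreover $(u,w)\to(f(\xi),R_sh(\xi))$ as $\tau\to0$, and $(u,w)\to(R_sf(\xi),h(\xi))$ as $\tau\to\pi$.
\end{prop}

\begin{proof}
Let $\gamma=ds/2$ and
\[
Z=v\cdot\eta-\cot\tau\,(1-\xi\cdot\eta)=\frac{z\cdot\eta-\cos\tau}{\sin\tau}.
\]
Define
\[
\Psi_f(\tau;\xi,v)=\int_{\Sp^d}f(\eta)\,Z_+^\gamma\,(1-\xi\cdot\eta)^{-d/2}\,d\eta .
\]
Locally uniformly in $\tau$ we have $|Z|\leq C|\xi-\eta|$, so the integrand is $O(|\xi-\eta|^{\gamma-d})$. After rotating $(\xi,v)$ to a fixed pair, dominated convergence shows that $\Psi_f$ is continuous and that $\Psi_1$ depends only on $\tau$.

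For fixed $(\xi,v,\eta)$ the function $Z_+^\gamma$ is locally absolutely continuous in $\tau$, and $\partial_\tau Z=(1-\xi\cdot\eta)/\sin^2\tau$. For fixed $\tau$ and $\eta$, the quantity $Z$ depends only on $z$. Hence Lemma \ref{lem-J} gives, wherever $Z\neq0$,
\[
\partial_\tau\big[Z_+^\gamma(1-\xi\cdot\eta)^{-d/2}\big]=\frac\gamma{\sin\tau}\,\J_\tau\big[Z_+^\gamma(1-\xi\cdot\eta)^{-d/2}\big].
\]
Both sides are nonnegative. Integrate over an interval in $\tau$ and against $f(\eta)\,d\eta$, using Tonelli's theorem. Since $\J_\tau\Psi_f$ is continuous, we obtain $\partial_\tau\Psi_f=s\theta\J_\tau\Psi_f$. In particular $\partial_\tau\Psi_1=s\theta\Psi_1$. So $u_f=\Psi_f/\Psi_1$ solves $\partial_\tau u_f=s\mathcal S_\tau u_f$.

The value $u_f(\tau;\xi,v)$ is a weighted mean of $f$ over a cap of radius $\tau$ that has $\xi$ on its boundary. Thus $\min f\leq u_f\leq\max f$, and $u_f\to f(\xi)$ as $\tau\to0$. As $\tau\to\pi$, the quotient $Z/|\cot\tau|$ tends to $1-\xi\cdot\eta$ and is bounded by $C|\xi-\eta|$. Since $(1-\xi\cdot\eta)^{\gamma-d/2}$ is a multiple of $|\xi-\eta|^{d(s-1)}$, we get $u_f\to R_sf(\xi)$.

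Take $u=u_f$ and $w(\tau;\xi,v)=u_h(\pi-\tau;\xi,-v)$. The substitution $(\tau,v)\mapsto(\pi-\tau,-v)$ sends $(z,\omega)$ to $(-z,\omega)$ and preserves $\theta$. So $w$ has the required properties.
\end{proof}

\section{Entropy estimates for the intertwining operators}

\begin{prop}\label{prop-sphere}
Let $0<s\leq s'$, and let $f,h,F$ be positive continuous functions on $\Sp^d$. Put $\mu_-=f\,R_sh$ and $\mu_+=h\,R_sf$. Then
\[
\frac1s\int\Big(\mu_-\log\frac f{\sqrt{\mu_-}}-\mu_+\log\frac{R_sf}{\sqrt{\mu_+}}\Big)\geq\frac1{s'}\int\Big(\mu_-\log\frac F{\sqrt{\mu_-}}-\mu_+\log\frac{R_{s'}F}{\sqrt{\mu_+}}\Big).
\]
If $s<s'$ and equality holds, then $\mu_-=\mu_+$ and $(R_sf/f)^{1/s}=(R_{s'}F/F)^{1/s'}$.
\end{prop}

\begin{proof}
Let $u,w$ be as in Proposition \ref{prop-kin}. Let $U$ be the solution of $\partial_\tau U=s'\mathcal S_\tau U$ that the same proposition associates with $F$ and $s'$. Set $r=uw$ and write
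\[
u=\sqrt r\,e^{\varphi},\qquad w=\sqrt r\,e^{-\varphi},\qquad U=\sqrt r\,e^{\chi}.
\]
Consider
\[
\Theta(\tau)=\frac1s\int_{\mathcal T}r\varphi-\frac1{s'}\int_{\mathcal T}r\chi .
\]
By bounded convergence, the assertion is that $\Theta(0^+)\geq\Theta(\pi^-)$. We show that $\Theta'\leq0$.

Let $\iint$ denote integration against the symmetric probability measure on $\mathcal T\times\mathcal T$ defined by $\J_\tau$. A tilde marks the value at the second point. Put $a=\varphi-\tilde\varphi$ and $c=\chi-\tilde\chi$. We have
\[
\partial_\tau r=s\theta\,(w\J_\tau u-u\J_\tau w),
\]
and in particular $\int\partial_\tau r=0$. Therefore
\[
\frac d{d\tau}\int r\chi=\int\chi\,\partial_\tau r+s'\theta\int r\,\frac{\J_\tau U}U-s'\theta\int r .
\]
Symmetrizing in the two points gives
\[
\int\chi\,\partial_\tau r=-s\theta\iint\sqrt{r\tilde r}\;c\sinh a,\qquad\int r\,\frac{\J_\tau U}U=\iint\sqrt{r\tilde r}\,\cosh c .
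\]
With $\epsilon=s/s'\in(0,1]$ we obtain
\[
\frac1{s'}\frac d{d\tau}\int r\chi=\theta\iint\sqrt{r\tilde r}\,(\cosh c-\epsilon c\sinh a)-\theta\int r .
\]
The same computation with $(u,s)$ in place of $(U,s')$ yields
\[
\frac1s\frac d{d\tau}\int r\varphi=\theta\iint\sqrt{r\tilde r}\,(\cosh a-a\sinh a)-\theta\int r .
\]
Hence
\[
\Theta'=\theta\iint\sqrt{r\tilde r}\,\big[\cosh a+(\epsilon c-a)\sinh a-\cosh c\big].
\]
By convexity, $\cosh a+(\epsilon c-a)\sinh a\leq\cosh(\epsilon c)$. Moreover $\cosh(\epsilon c)\leq\cosh c$. This proves $\Theta'\leq0$.

Suppose that $\epsilon<1$ and equality holds. Then $c=0$ and $a=\epsilon c=0$ almost everywhere. By continuity, for each $\tau$ the functions $\varphi$ and $\chi$ depend only on $z$. Consequently
\[
\frac{\J_\tau u}u=\frac{\J_\tau w}w=\frac{\J_\tau U}U .
\]
So $\partial_\tau r=0$ and $s^{-1}\partial_\tau\log u=(s')^{-1}\partial_\tau\log U$. Integration over $(0,\pi)$ gives the last statement.
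\end{proof}

We now pass to $B$. Let $0<t\leq t'$, and let $f,h,F$ be positive continuous functions on $B$. Starting from $f_0=f$, $F_0=F$ and $h_L=h$, define
\begin{equation}\label{chain}
f_j=R_{\alpha_j,t\sigma_j}f_{j-1},\qquad F_j=R_{\alpha_j,t'\sigma_j}F_{j-1},\qquad h_{j-1}=R_{\alpha_j,t\sigma_j}h_j,
\end{equation}
and put $\mu_j=f_jh_j$. By Lemma \ref{lem-fact} and the symmetry of all these operators,
\[
f_L=I_tf,\qquad F_L=I_{t'}F,\qquad\mu_0=f\,I_th,\qquad\mu_L=h\,I_tf .
\]

\begin{prop}\label{prop-B}
With this notation,
\begin{equation}\label{ent-B}
\frac1t\int_B\Big(\mu_0\log\frac f{\sqrt{\mu_0}}-\mu_L\log\frac{I_tf}{\sqrt{\mu_L}}\Big)\geq\frac1{t'}\int_B\Big(\mu_0\log\frac F{\sqrt{\mu_0}}-\mu_L\log\frac{I_{t'}F}{\sqrt{\mu_L}}\Big).
\end{equation}
If $t<t'$ and equality holds, then $\mu_j=\mu_{j-1}$ and $(f_j/f_{j-1})^{1/t}=(F_j/F_{j-1})^{1/t'}$ for all $j$.
\end{prop}

\begin{proof}
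On each $\alpha_j$-fiber apply Proposition \ref{prop-sphere} to $f_{j-1},h_j,F_{j-1}$, with $s=t\sigma_j$ and $s'=t'\sigma_j$. Then $\mu_-=\mu_{j-1}$ and $\mu_+=\mu_j$. Multiply by $\sigma_j$ and integrate over the fibers. The result is $\Theta_{j-1}\geq\Theta_j$, where
\[
\Theta_j=\frac1t\int_B\mu_j\log\frac{f_j}{\sqrt{\mu_j}}-\frac1{t'}\int_B\mu_j\log\frac{F_j}{\sqrt{\mu_j}} .
\]
Thus $\Theta_0\geq\Theta_L$, which is (\ref{ent-B}). The deficit in Proposition \ref{prop-sphere} depends continuously on the fiber. So equality in (\ref{ent-B}) forces equality on every fiber at every step.
\end{proof}

\section{Proof of the theorems}

\begin{proof}[Proof of Theorem \ref{thm-mono}]
Clearly $\E(1)=1$. Let $t<t'$, and assume first that $\mu,\nu$ are positive and continuous. We apply (\ref{ent-B}) with
\[
f=\mu^{(1+t)/2},\qquad h=\nu^{(1+t)/2}/\E(t),\qquad F=\mu^{(1+t')/2}.
\]
Then $\mu_0$ and $\mu_L$ are densities. Put
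\[
Y=\frac12\int_B(\mu_0\log\mu+\mu_L\log\nu),\qquad S=\frac12\int_B\Big(\mu_0\log\frac{\mu_0}\mu+\mu_L\log\frac{\mu_L}\nu\Big).
\]
By Jensen's inequality $S\geq0$. Since $I_tf/\sqrt{\mu_L}=\sqrt{\mu_L}/h$, the left side of (\ref{ent-B}) equals $Y-(S+\log\E(t))/t$. Again by Jensen's inequality,
\[
\int_B\mu_L\log\frac{\nu^{(1+t')/2}\,I_{t'}F}{\mu_L}\leq\log\E(t').
\]
So the right side of (\ref{ent-B}) is at least $Y-(S+\log\E(t'))/t'$. Therefore
\[
\frac{\log\E(t')}{t'}-\frac{\log\E(t)}t\geq\Big(\frac1t-\frac1{t'}\Big)S\geq0 .
\]

A bounded density is an $L^1$ limit of uniformly bounded, positive, continuous densities. Their powers converge in $L^2$, where $I_t$ is a contraction, so the inequality passes to the limit. For general densities we truncate, normalize, and use monotone convergence.
\end{proof}

For a positive continuous function $\mu$ on $B$ and $\alpha\in\Pi$, put
\[
\ell_\alpha=\log\big(\mu/R_{\alpha,1}\mu\big).
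\]
Thus $e^{\ell_\alpha}$ is the conditional density of $\mu$ on the $\alpha$-fibers. The next two lemmas determine the extremals. Both concern a positive continuous density $\mu$ such that
\begin{equation}\label{EL}
I_t\big(\mu^{(1+t)/2}\big)=\mu^{(1-t)/2}\qquad\text{for all }t>0 .
\end{equation}

\begin{lem}\label{lem-fibers}
Assume (\ref{EL}). Then:
\begin{enumerate}
\item[(a)] $\log\mu=\sum_{\alpha\in\Pi}c_\alpha\ell_\alpha$.
\item[(b)] On each $\alpha$-fiber, $e^{\ell_\alpha}=\big((1-|y|^2)/|\xi-y|^2\big)^{m_\alpha}$ for some $y$ with $|y|<1$.
\item[(c)] If $\mu$ is constant on a fiber, then every $\ell_\alpha$ is constant on that fiber.
\end{enumerate}
\end{lem}

\begin{proof}
Use (\ref{chain}) with $f=h=\mu^{(1+t)/2}$ and $F=\mu^{(1+t')/2}$, where $t<t'$ are arbitrary. By (\ref{EL}), $\mu_0=\mu_L=\mu$ and both sides of (\ref{ent-B}) equal $\Ent\mu$. By Proposition \ref{prop-B}, $\mu_j=\mu$ for all $j$, and $(f_j/f_{j-1})^{1/t}$ does not depend on $t$. So there are functions $\psi_j$, independent of $t$, with
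\[
f_j=\sqrt\mu\,e^{t\psi_j},\qquad h_j=\sqrt\mu\,e^{-t\psi_j},\qquad\psi_0=-\psi_L=\tfrac12\log\mu .
\]
Take $t=1/\sigma_j$. The $j$-th operator in (\ref{chain}) is then the mean over the $\alpha_j$-fibers, so $h_{j-1}$ is constant on them. This means that
\begin{equation}\label{psi-const}
\psi_{j-1}-\tfrac12\sigma_j\log\mu\quad\text{is constant on the $\alpha_j$-fibers.}
\end{equation}
For the same $t$ we have $f_{j-1}=\mu/h_{j-1}$, and hence $f_j=(R_{\alpha_j,1}\mu)/h_{j-1}$. Therefore
\begin{equation}\label{psi-step}
\psi_j=\psi_{j-1}-\sigma_j\ell_{\alpha_j}.
\end{equation}
Summing (\ref{psi-step}) over $j$ and using Lemma \ref{lem-fact}, we get (a).

Choose the reduced expression with $\alpha_1=\alpha$. Then (\ref{psi-step}) gives $f_1=\mu^{(1+t)/2}e^{-t\ell_\alpha}$. On an $\alpha$-fiber, the density $e^{\ell_\alpha}$ therefore satisfies $R_te^{(1+t)\ell_\alpha/2}=e^{(1-t)\ell_\alpha/2}$. So $e^{(1+t)\ell_\alpha/2}$ is an extremal in Lieb's inequality for $t<1$, and (b) follows from Theorem \ref{thm-Li}.

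Finally, let $\mu$ be constant on a $\beta$-fiber. Then $\ell_\beta=0$ there. For $\alpha\neq\beta$ choose $\alpha_1=\alpha$ and $\alpha_2=\beta$. Since $\psi_1=\frac12\log\mu-\ell_\alpha$, statement (\ref{psi-const}) with $j=2$ proves (c).
\end{proof}

\begin{lem}\label{lem-rigid}
Assume (\ref{EL}). Then $\mu=P(x,\cdot)$ for some $x\in X$.
\end{lem}

\begin{proof}
Put $D(b,b')=\delta(b,b')\sqrt{\mu(b)\mu(b')}$. Equation (\ref{EL}) says that
\[
\int_BD(b,b')^{t-1}\mu(b')\,db'=\int_B\delta(b,b')^{t-1}db' .
\]
Taking $t$-th roots and letting $t\to\infty$, we find $\max D=1$.

By (\ref{cov}), replacing $\mu$ with $\mu^g=J_g\cdot(\mu\circ g)$ preserves (\ref{EL}) and replaces $D(b,b')$ with $D(gb,gb')$. It suffices to find $g$ with $\mu^g=1$. The maximum of $D$ is attained on the open orbit, so we may assume that $D(b_0,\iota b_0)=1$.

An element $a\in A$ fixes $b_0$ and $\iota b_0$. Its Jacobian at $b_0$ along the $\alpha$-fiber is $e^{-m_\alpha\alpha(\log a)}$. Conditional measures are carried to conditional measures, so passing to $\mu^a$ changes $\ell_\alpha(b_0)$ by $-m_\alpha\alpha(\log a)$. The simple roots form a basis. Hence we may also assume that $\ell_\alpha(b_0)=0$ for all $\alpha\in\Pi$.

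We make the following observation.

\smallskip
$(*)$ \emph{If $\mu(b)\mu(\iota b)=1$ and $\ell_\alpha(b)=0$, then $\mu$ is constant on the $\alpha$-fiber through $b$.}
\smallskip

Indeed, both $D(\cdot,\iota b)$ and $\delta(\cdot,\iota b)$ attain their maximum at $b$. So the restriction of $\mu$ to the fiber, which is smooth by Lemma \ref{lem-fibers}(b), has a critical point at $b$. If $b$ corresponds to $\xi\in\Sp^{m_\alpha}$, then $y=r\xi$ with $-1<r<1$. Now $1=e^{\ell_\alpha(b)}=((1+r)/(1-r))^{m_\alpha}$ forces $y=0$. This proves $(*)$.

Consider the set
\[
\Omega=\{b\in B:\ \ell_\alpha(b)=\ell_\alpha(\iota b)=0\text{ for all }\alpha\in\Pi\}.
\]
We claim that $b_0\in\Omega$. By Lemma \ref{lem-fibers}(a), $\mu(b_0)=1$, and so $\mu(\iota b_0)=1$. By $(*)$, $\mu=1$ on every fiber through $b_0$. Since $\mu(b)\mu(\iota b)=D(b,\iota b)^2\leq1$ for all $b$, it follows that $\mu\leq1$ on every fiber through $\iota b_0$. Thus $\ell_\alpha(\iota b_0)\geq0$ for all $\alpha$. But $\sum c_\alpha\ell_\alpha(\iota b_0)=\log\mu(\iota b_0)=0$ and all $c_\alpha>0$. This proves the claim.

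Now let $b\in\Omega$. Then $\mu(b)=\mu(\iota b)=1$. By $(*)$, $\mu$ is constant on all fibers through $b$ and through $\iota b$. By Lemma \ref{lem-fibers}(c), every $\ell_\alpha$ vanishes on these fibers. Since $\iota$ maps fibers to fibers, $\Omega$ contains every fiber through $b$. Any two points are joined by a chain of fibers, so $\Omega=B$. Lemma \ref{lem-fibers}(a) then gives $\mu=1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-HLS}]
Normalize $\|f\|_p=\|h\|_p=1$, and put $\mu=f^p$ and $\nu=h^p$. The left side of (\ref{HLS}) is $C(t)\E(t)$. By Theorem \ref{thm-mono}, $\E(t)\leq1$ for $t<1$ and $\E(t)\geq1$ for $t>1$. This proves both inequalities. If $\mu=\nu=P(x,\cdot)$, then $\E\equiv1$ by (\ref{intertw}).

Conversely, suppose that $\E(t_1)=1$ for some $t_1\neq1$. By monotonicity, $\E=1$ on the interval between $t_1$ and $1$. With $D(b,b')=\delta(b,b')\sqrt{\mu(b)\nu(b')}$, this means that on that interval
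\[
\iint D^{t-1}\,\mu(b)\nu(b')\,db\,db'=\iint\delta^{t-1}\,db\,db' .
\]
A probability law on $(0,\infty)$ is determined by its Mellin transform on an interval where that transform is finite. So the law of $D$ under $\mu\otimes\nu$ is the law of $\delta$ under $db\,db'$. In particular $\E\equiv1$ on $(0,\infty)$, and $D\leq1$ almost everywhere.

For $0<t<1$, the inequality already proved says that $I_t:L^{2/(1+t)}\to L^{2/(1-t)}$ has norm one. The equality case of H\"older's inequality therefore gives
\begin{equation}\label{EL2}
I_t\big(\mu^{(1+t)/2}\big)=\nu^{(1-t)/2},\qquad I_t\big(\nu^{(1+t)/2}\big)=\mu^{(1-t)/2}.
\end{equation}
Since $\delta^{t-1}\geq1$, both $\mu$ and $\nu$ are bounded below by a positive constant. Since $D\leq1$ and $\delta(b,b')\to1$ as $b'\to\iota b$, they are also bounded above. The operator $I_t$ is a convolution on $K$ with an integrable function, so (\ref{EL2}) shows that $\mu$ and $\nu$ are continuous.

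By Lemma \ref{lem-fact}, $I_t$ tends to the identity on $C(B)$ as $t\to0$. Letting $t\to0$ in (\ref{EL2}), we obtain $\mu=\nu$. Both sides of (\ref{EL2}) are now analytic in $t>0$, so (\ref{EL}) holds. Lemma \ref{lem-rigid} completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-exp}]
Let $f,h$ first be positive and continuous, and take $\mu=f$, $\nu=h$. Then $\E$ is differentiable, and $\E'(1)\geq0$ by Theorem \ref{thm-mono}. Since $C'(1)=\int_B\log\delta(b,b')\,db'$,
\[
2\E'(1)=\Ent f+\Ent h-\int_Bh\,Tf .
\]
This is the first inequality. In the general case, convolve $f$ and $h$ with a positive continuous approximate identity on $K$. This does not increase their entropy. Because $-\log\delta\geq0$, Fatou's lemma allows us to pass to the limit.

The function $Tf$ is bounded below. Let $T_k=\min(Tf,k)$ and $h=e^{T_k}/\int e^{T_k}$. Then
\[
\log\int_Be^{T_k}=\int_Bh\,T_k-\Ent h\leq\Ent f .
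\]
Letting $k\to\infty$ gives (\ref{exp}).

Write $P_x=P(x,\cdot)$. Differentiating (\ref{intertw}) at $t=1$, we find
\begin{equation}\label{TP}
TP_x=\log P_x+\Ent P_x .
\end{equation}
This gives the stated cases of equality. It also gives $\int_B\exp\beta(TP_x-\Ent P_x)=\int_BP_x^\beta$. For $\beta>1$ the last integral is unbounded in $x$, because $P_x\,db$ tends to a point mass when $x$ tends to infinity in a regular direction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-Sob}]
For $t$ in the given range, $t\sigma_j<1$ for all $j$. By (\ref{eigen}) and Lemma \ref{lem-fact}, $I_t$ is injective on $L^2(B)$. On each $K$-isotypic subspace, which is finite-dimensional, $I_t$ is self-adjoint and continuous in $t$. It tends to the identity as $t\to0$. Hence it is positive definite.

Let $p=2/(1+t)$. By the Cauchy-Schwarz inequality and (\ref{HLS}), for $f\in L^2(B)$,
\[
|\langle u,f\rangle|^2\leq\langle I_t^{-1}u,u\rangle\,\langle I_tf,f\rangle\leq\langle I_t^{-1}u,u\rangle\,\|f\|_p^2 .
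\]
Since $p'=2/(1-t)$, the result follows by duality.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-X}]
(i) Put $t=2/p-1$, so that $\zeta=t|\rho|$. The differential equation follows from $\Delta_xP^{(1-t)/2}=(t^2-1)|\rho|^2P^{(1-t)/2}$. By (\ref{intertw}) and the symmetry of $I_t$,
\[
U_f(kx)=\int_BP(x,b)^{1/p}\,(I_tf)(kb)\,db .
\]
Minkowski's inequality bounds the $L^{p'}(K)$ norm of this function by $U_1(x)\|I_tf\|_{p'}$. By Theorem \ref{thm-HLS}, $\|I_tf\|_{p'}\leq\|f\|_p$.

(ii) By (\ref{TP}) and the symmetry of $\delta$,
\[
V_f(x)=\int_B(f-1)\,TP_x=\int_BP_x\,Tf .
\]
So $V_f$ is harmonic. By Jensen's inequality, $e^{V_f(kx)}\leq\int_BP(kx,b)\,e^{Tf(b)}db$. Integrate over $K$ and use (\ref{exp}).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-LW}]
Let $\mu$ be a positive continuous density. Put $F_0=\mu$ and $F_j=R_{\alpha_j,\sigma_j}F_{j-1}$, so that $F_L=I_1\mu=1$. On each $\alpha_j$-fiber apply Proposition \ref{prop-sphere} with
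\[
s=1,\qquad s'=\sigma_j,\qquad f=\mu,\qquad h=\mu/R_{\alpha_j,1}\mu,\qquad F=F_{j-1}.
\]
Here $\mu_-=\mu_+=\mu$, and we obtain $\int_B\mu\log(F_{j-1}/F_j)\leq\sigma_j\int_B\mu\,\ell_{\alpha_j}$. Summing over $j$ gives
\[
\Ent\mu\leq\sum_{\alpha\in\Pi}c_\alpha\big(\Ent\mu-\Ent R_{\alpha,1}\mu\big),
\]
that is, $\sum_\alpha p_\alpha^{-1}\Ent R_{\alpha,1}\mu\leq\Ent\mu$.

By approximation we may assume that the $f_\alpha$ are positive and continuous. Take $\mu$ proportional to $\prod_\alpha f_\alpha$. Then
\begin{align*}
\log\int_B\prod_\alpha f_\alpha&=\sum_\alpha\int_B\mu\log f_\alpha-\Ent\mu\\
&\leq\sum_\alpha\Big(\int_B(R_{\alpha,1}\mu)\log f_\alpha-\frac1{p_\alpha}\Ent R_{\alpha,1}\mu\Big)\leq\sum_\alpha\log\|f_\alpha\|_{p_\alpha},
\end{align*}
where the last step is Jensen's inequality.
\end{proof}

We end with two questions that this article leaves open.

\begin{rem}
The root system was assumed reduced only so that the fibers are boundaries of real hyperbolic spaces. An analogue of Proposition \ref{prop-sphere} for the boundaries of the other rank one spaces would extend our inequalities to all symmetric spaces of noncompact type. We do not know whether it holds. Secondly, our results concern the boundary of $X$ and eigenfunctions on $X$. They do not determine the best constant $C$ in Theorem \ref{thm-Bh}.
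\end{rem}

\end{document}
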